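\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,stmaryrd,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\FIXP}{\mathrm{FIXP}}
\newcommand{\PPAD}{\mathrm{PPAD}}
\newcommand{\Gc}{\mathcal C}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\San}{San}
\DeclareMathOperator{\fuse}{fuse}
\DeclareMathOperator{\step}{step}
\DeclarePairedDelimiter{\clip}{\llbracket}{\rrbracket}

\title{A PCP Theorem for FIXP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
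\maketitle

\begin{abstract}
Existing $\FIXP$-hardness results for equilibrium computation require every participant to be in equilibrium. We prove a PCP theorem for $\FIXP$ that removes this requirement. There are constants $\varepsilon,\delta>0$ such that:
\begin{itemize}
\item exactly satisfying all but a $\delta$ fraction of the gates of a bounded-fan-out generalized circuit is as hard as every problem in $\FIXP$;
\item finding a rational point within average distance $\varepsilon$ of such an assignment is $\FIXP_a$-complete;
\item both statements extend to graphical games and to three second-price auction models in which a $\delta$ fraction of the participants may behave arbitrarily.
\end{itemize}
The proof is a gap amplification for fixed-point equations. Each gate is evaluated by a committee running Byzantine agreement over the reals. The committees are implemented on real Hadamard codes, using a feedback circuit that turns an arbitrary table into one that agrees exactly with a codeword in almost every position.
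\end{abstract}

\tableofcontents

\section{Introduction}
Does an exact equilibrium become easier to find if a few participants may be ignored? Exact equilibrium computation is captured by the class $\FIXP$, and the task of getting close to an exact equilibrium by its discrete counterpart $\FIXP_a$~\cite{EY10}. Complete problems now include three-player Nash equilibrium~\cite{EY10}, Hylland--Zeckhauser equilibrium~\cite{LTY26}, and several models of automated bidding~\cite{Shi26,HLY26}. The reductions behind these results use the equilibrium condition of every participant. In a large market, however, one might be content with an outcome that is exactly stable for almost everybody.

The question can be posed for \emph{generalized circuits}. Such a circuit has variables $x_1,\ldots,x_N\in[0,1]$ and one \emph{gate} for each variable, of one of the forms
\begin{equation}\label{eq:gates}
 x_i=1-x_j,\qquad x_i=\min\{1,x_j+x_k\},\qquad x_i=x_j^2 .
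\end{equation}
Dependencies may be cyclic. Brouwer's theorem provides an assignment satisfying all gates, and finding one is $\FIXP$-complete~\cite[Proposition~5.6]{FGHLP23}. Call an assignment a \emph{$\delta$-solution} if it satisfies all but at most $\delta N$ gates exactly.

Robust hardness of this kind is known for two neighboring classes. For $\PPAD$, where gates need only hold approximately, it was conjectured by Babichenko, Papadimitriou, and Rubinstein~\cite{BPR16}, and a proof has recently been announced~\cite{Ope26}. For the existential theory of the reals, where the constraints need not have a solution, it was proved by Stade~\cite{Sta26}. Neither result gives $\FIXP$-hardness, which involves both exact values and guaranteed existence. We therefore ask:
\begin{quote}\itshape
Is satisfying almost all gates of a generalized circuit exactly as hard as satisfying all of them?
\end{quote}

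We show that it is. Say that a search problem is \emph{$\FIXP$-hard with arithmetic decoding} if every $\FIXP$ instance can be mapped to it in polynomial time, so that any solution of the image yields an exact solution of the original using polynomially many real arithmetic operations and comparisons. The usual decoding, which reads each output from one variable, is unsuitable here, because any one variable of a bounded-fan-out circuit can be altered by violating a few gates.

\begin{theorem}[see also Theorem~\ref{thm:main}]\label{thm:exact}
There is a constant $\delta>0$ such that finding a $\delta$-solution of a generalized circuit of fan-out at most three belongs to $\FIXP$ and is $\FIXP$-hard with arithmetic decoding.
\end{theorem}

The discrete version allows constant error in the coordinates as well. It is a statement about ordinary polynomial-time reductions.

\begin{theorem}\label{thm:approx}
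There are constants $\varepsilon,\delta>0$ for which the following problem is $\FIXP_a$-complete. Given an $N$-gate generalized circuit of fan-out at most three, find a rational vector $\tilde y$ such that $\|\tilde y-y\|_1\le\varepsilon N$ for some $\delta$-solution $y$.
\end{theorem}

Theorem~\ref{thm:approx} concerns points near an exact $\delta$-solution. In contrast, finding a point that nearly satisfies the gates is in $\PPAD$. Thus the distinction between these two notions of approximation, drawn in~\cite{EY10}, survives when both the error and the fraction of ignored gates are constant. Our reductions are deterministic. We do not estimate the constants or the degree of the polynomial blowup.

\subsection{Weak Equilibria in Games and Auctions}
A \emph{$\delta$-weak equilibrium} is a profile in which all but a $\delta$ fraction of the participants satisfy their equilibrium conditions exactly. In a game, this condition is to play a best response. In an auction, it is to meet the financial constraint, with equality unless the bidder's multiplier or participation probability is maximal. The allocation and pricing rules remain in force for everyone.

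\begin{theorem}\label{thm:equilibria}
For suitable constants $\varepsilon,\delta>0$, the conclusions of Theorems~\ref{thm:exact} and~\ref{thm:approx} hold for $\delta$-weak equilibria in:
\begin{itemize}
\item bounded-degree graphical games with two actions per player;
\item second-price pacing with return-on-investment (ROI) constraints and any fixed rational multiplier cap greater than one;
\item budget-constrained generalized second-price (GSP) sponsored shopping;
\item budget-constrained second-price throttling.
\end{itemize}
Distance is averaged over the participants' probabilities or multipliers.
\end{theorem}
The auction models are those of~\cite[Definitions~5.1, 6.1, and~7.1]{Shi26}. Shimizu~\cite{Shi26} and Huang, Liu, and Yan~\cite{HLY26} prove their $\FIXP$-completeness for $\delta=0$. The latter paper also proves $\FIXP_a$-completeness for $\delta=0$, with the accuracy given as input.

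\subsection{Background and Related Work}
\paragraph{PCP Theorems}
We follow the outline of Dinur's proof~\cite{Din07} of the PCP theorem~\cite{AS98,ALMSS98}: amplify using walks in an expander, return to a fixed gate set, and repeat. The second-moment argument in Section~\ref{sec:amp} is hers, and walks of random length were introduced into that proof by Radhakrishnan~\cite{Rad06}. Baartse and Meer~\cite{BM15} and Stade~\cite{Sta26} carry this outline over to real constraint systems. Stade's inner verifier, like our inner circuit, uses a real analogue of the Hadamard code. The $\PPAD$ construction of~\cite{Ope26} is based on encoded End-of-Line paths and has quasilinear size. It synchronizes replicas approximately by expander averaging, whereas we need them to agree exactly.

\paragraph{Fault Tolerance}
We use the Byzantine agreement protocol of Lamport, Shostak, and Pease~\cite{LSP82}, Upfal's routing scheme~\cite{Upf94} for the almost-everywhere model of~\cite{DPPU88}, and an induction of Hirt and Maurer~\cite{HM00}. Our voting circuit uses a trimmed average, as in approximate agreement~\cite{DLPSW86}. Fault-tolerant routing and computation have previously been used to construct PCPs~\cite{BMV24,ABGNV26}. Reducing errors in linear functions on the cube by hypercontractivity appears in~\cite{ABPSS24}.

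\paragraph{Pseudogates}
Many of our constructions enforce a relation through a cycle of equations. This is the pseudogate principle of Filos-Ratsikas, Hansen, H\o gh, and Hollender~\cite{FRHH23}, which also underlies Shimizu's inverse gate~\cite{Shi26}. Our task is to make such cycles work when a constant fraction of their gates fail.

\section{Proof Overview}
\subsection{The Challenge of Correcting Errors}
A PCP for constraint satisfaction only has to detect a false assignment. Detection is not enough in a generalized circuit. If we freeze any set of variables at arbitrary values, Brouwer's theorem satisfies all remaining gates. The circuit must therefore compute the right values despite the frozen variables, and it must do so without any residual numerical error.

We transform a circuit into one that is larger by a constant factor and whose $\delta$-solutions yield $(\delta/10)$-solutions of the original. Each gate is evaluated by a committee whose members live at nearby \emph{sites} of an expander. Members communicate over links corresponding to walks of length at most $2t$. Since a typical link serves $\Theta(t)$ committees, corrupting a $\delta$ fraction of the links disables only an $O(\delta/t)$ fraction of the committees (Section~\ref{sec:amp}). The main work is to implement a site by gates so that the tolerated fraction of failures does not depend on $t$.

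\subsection{Majority without Comparisons}
Our inner circuit can perform many arithmetic operations but only a few comparisons. Agreement protocols need majority votes, so we use
\begin{equation}\label{eq:maj}
 \maj(a,b,c)=\mu-\sqrt[3]{(a-\mu)(b-\mu)(c-\mu)/2},\qquad \mu=(a+b+c)/3 .
\end{equation}
This returns the repeated value whenever two arguments agree. We also replace each exact clipping operation by a cycle of comparisons that may answer arbitrarily between two thresholds. A site is then a cloud of \emph{processors}, each of which computes just one sign. Together these signs encode all the comparisons the site needs (Section~\ref{sec:sites}).

\subsection{Exact Codewords from Feedback}
A processor stores a vector $x$ as the table $a\mapsto\langle a,x\rangle$ on $\{\pm1\}^k$. A faulty neighbor may send it any table, so it must first turn that table into a codeword. We construct a map that fixes codewords, halves small errors, and makes large errors rarer. Every fixed point of this map is an exact codeword outside a small set. A feedback weight pulls the fixed point towards the input, and we show that the weight can be positive only if the input was already close to a codeword (Section~\ref{sec:proc}). The replicas of this weight, and of every table entry, are kept equal by a voting circuit (Section~\ref{sec:tables}).

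\section{Preliminaries}
Write $\clip t$ for clipping to $[0,1]$ and $\clip t_B$ for clipping to $[-B,B]$. Norms without subscripts are Euclidean for vectors and $L_2$ under the uniform measure for functions.

A \emph{circuit} always means a generalized circuit with the gates~\eqref{eq:gates}. Its \emph{fan-out} is the largest number of input positions occupied by one variable. A complete problem for $\FIXP_a$ is to find a rational vector within $2^{-m}$ of an exact solution in every coordinate, with $m$ in unary~\cite{EY10,FGHLP23}.

A \emph{gadget} for a function is a set of gates that, when all are satisfied, force the correct output for every input. The equation $h=1-h$ supplies the constants $1/2$ and $1$, and $\min\{1,2-u-v\}$ is available. Hence $\clip{au+bv+c}$ has a gadget of size polynomial in the bit length of the rationals $a,b,c$~\cite[Lemma~4.6]{Shi26}. Call a function on a bounded box \emph{elementary} if it is built from rational constants, $+$, $\times$, $\min$, and $\max$. By rescaling and polarization, every fixed elementary function has a gadget of constant size. Two complements copy a variable. Thus fan-out $F$ can be reduced to two with a constant-factor increase in size, so that $\delta$-solutions restrict to $O(F\delta)$-solutions.

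\paragraph{Expanders}
A \emph{$\nu$-expander} is a regular undirected multigraph whose nontrivial normalized eigenvalues have absolute value at most $\nu$. For each $\nu>0$ there is a degree $d$, which we take divisible by ten, for which such graphs can be constructed in polynomial time on any number of vertices~\cite{Din07,HLW06}. A \emph{core} is a vertex set in which every vertex has more than $0.9d$ neighbors inside the set.

\begin{lemma}\label{lem:exp}
The following hold in a $d$-regular $\nu$-expander with $\nu\le1/100$.
\begin{enumerate}[label=(\alph*)]
\item For a set $S$ and $g>0$, at all but a $(\nu/g)^2$ fraction of the vertices, the fraction of neighbors in $S$ differs from the density of $S$ by less than $g$.
\item A nonempty set in which every vertex has more than $0.8d$ neighbors inside the set has density greater than $0.79$.
\item A set $T$ of density at most $1/1000$ is disjoint from a core that omits at most $2|T|$ vertices.
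\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Chebyshev's inequality. A set $U$ of density $\rho$ spans at most $(\rho+\nu)d|U|$ directed edges, which gives (b). For (c), assume $T\ne\varnothing$, start from $U=T$, and repeatedly add a vertex with at least $0.1d$ neighbors in $U$. If $|U|$ reached $2|T|$, then $U$ would span at least $0.1d|U|$ directed edges, contradicting the same bound. Take the complement of the final set.
\end{proof}

\paragraph{Radical Functions and Agreement}
A \emph{radical} function is computed by an acyclic program with the constants $1,\frac12,\frac13$ and the operations $+$, $-$, $\times$, real cube root, and $u\mapsto1/(1+u^2)$. It is continuous everywhere. The function~\eqref{eq:maj} is radical. If $a=b$, the three deviations from $\mu$ are $s,s,-2s$, so its value is $\mu+s=a$. We also use the radical function
\[
 \sigma(c)=\frac{2c^2}{1+(2c-1)^2}=\frac{c^2}{c^2+(1-c)^2},
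\]
which maps $\R$ into $[0,1]$ and fixes $0$ and $1$.

\begin{lemma}[cf.~\cite{HM00}]\label{lem:maj}
Let $\mathcal S$ be a family of nonempty, pairwise intersecting subsets of $[n]$. There is a radical function on $\R^n$ that returns $a$ whenever all coordinates in some member of $\mathcal S$ equal $a$.
\end{lemma}
\begin{proof}
If $|\mathcal S|\le2$, return a coordinate common to all members. Otherwise choose three members and apply $\maj$ to the functions for the three families obtained by deleting one of them. Every member survives in at least two of these families.
\end{proof}
In particular, every arity has a radical \emph{majority function}, meaning a function that returns $a$ when more than half of its arguments equal $a$.

\begin{lemma}[Byzantine agreement; \cite{LSP82}]\label{lem:byz}
For every $n$ there is a finite protocol for $n$ parties with real inputs that uses only copying and arbitrary fixed majority functions and has the following property. Suppose that more than $2n/3$ parties follow the protocol and that messages between them arrive unchanged. Then these parties all output the same vector in $\R^n$, and the entry of each of them is its input.
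\end{lemma}
This is the oral-message algorithm, run once with each party as the sender. We use it as a statement about transcripts, so it applies when messages are variables in simultaneous equations.

\paragraph{The Cube}
Let $\Omega=\{\pm1\}^k$, with coordinates numbered from zero, and let $\ell_x(a)=\langle a,x\rangle$. The noise operator $T_{1/2}$ resamples each coordinate with probability $1/2$. It multiplies Fourier level $j$ by $2^{-j}$. Hypercontractivity~\cite{OD14} gives
\begin{equation}\label{eq:hyper}
 \|T_{1/2}\mathbf 1_E\|\le\rho^{4/5}\quad\text{for every set $E$ of measure $\rho$.}
\end{equation}
Since $\E\ell_x^4\le3\|x\|^4$, a set of measure at most $3/16$ carries at most three quarters of $\E\ell_x^2$. Hence
\begin{equation}\label{eq:anti}
 \|x\|\le2\|f\|\quad\text{if $\ell_x=f$ outside a set of measure at most $3/16$.}
\end{equation}

\section{Table Programs}\label{sec:tables}
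\subsection{Model}
A \emph{$(p,q)$-quantile} of a list is a number $y$ such that at least a $p$ fraction of the list is $\le y$ and at most a $q$ fraction is $<y$. A map between finite sets is \emph{balanced} if all its fibers have the same size.

\begin{definition}[Table program]
A table program is a finite collection of real-valued tables. Each has an index set whose size is a power of two, a bounded range, and a rule of one of two kinds.
\begin{itemize}
\item A \emph{local rule} requires $f(i)=F_i(g_1(\pi_1i),\ldots,g_r(\pi_ri))$. Here the $g_j$ are tables, the maps $\pi_j$ are balanced, and $F_i$ is an elementary function into the range of $f$.
\item A \emph{vote} at levels $0<p<q<1$ requires $f(i)$ to be a $(p,q)$-quantile of a table $g$ restricted to $\pi^{-1}(i)$, where $\pi$ is balanced.
\end{itemize}
Rules may form cycles. A \emph{scalar} is a table with one entry.
\end{definition}
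The default levels are $(1/3,2/3)$. Such a vote lies in every interval that contains more than two thirds of its inputs.

\begin{theorem}[Implementing tables]\label{thm:tables}
Fix $\zeta\in(0,1)$, finitely many ranges, elementary functions, and pairs of levels, and a bound on the number of rules reading any table. There are constants $C$ and $\delta_*>0$ with the following property. Take a program with these ingredients and a power of two $M$ at least the size of each table. In polynomial time we can construct a circuit of fan-out at most $C$ in which each table owns between $M$ and $CM$ gates. Every assignment defines values for all tables, within their ranges, such that:
\begin{itemize}
\item if a table and the tables it reads each own at most $\delta_*M$ violated gates, its rule holds at all but a $\zeta$ fraction of its entries;
\item if a scalar $s$ owns no violated gate, a designated variable equals $\clip s$.
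\end{itemize}
\end{theorem}

\subsection{Gate Construction}
\begin{lemma}[Exact voting]\label{lem:vote}
Fix a range, levels $p<q$, and $\gamma>0$. There is $\xi>0$ such that, for every $m$, some bounded-fan-out circuit with $m$ inputs, $m$ outputs, and $O(m)$ gates has the following property. If at most $\xi m$ gates are violated, then all but $\gamma m$ outputs equal a single $(p,q)$-quantile of the inputs.
\end{lemma}
\begin{proof}
Put $g=(q-p)/4$ and place the inputs on a $d$-regular $\nu$-expander. At a vertex $v$, let $l_v$ and $h_v$ be the $\lceil(p+g)d\rceil$-th and $\lceil(p+3g)d\rceil$-th smallest inputs at its neighbors. Impose
\[
 y_v=\operatorname{median}(l_v,\mu_v,h_v),
\]
where $\mu_v$ is the average of the $(d/10)$-th smallest and $(d/10)$-th largest $y$-values at the neighbors of $v$. The output at $v$ is a median of these neighboring $y$-values.

The $(p,q)$-quantiles form an interval $[y_-,y_+]$. Let $y_0$ be a $(p+2g,p+2g)$-quantile. Apply Lemma~\ref{lem:exp}(a) to the sets of inputs that are $<y_-$, $\le y_0$, $<y_0$, and $\le y_+$. All but a $4(\nu/g)^2$ fraction of the vertices then satisfy
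\[
 y_-\le l_v\le y_0\le h_v\le y_+ .
\]
For small $\nu$ and $\xi$, there is a nonempty core $P$ whose vertices satisfy these inequalities and have no violated gate.

Suppose that $Y=\max_{v\in P}y_v$ exceeds $y_0$, and let $v\in P$ attain it. Since $l_v<Y$, we have $\mu_v\ge Y$ and $Y\le h_v\le y_+$. Fewer than $d/10$ neighbors of $v$ have value above $Y$, so both order statistics defining $\mu_v$ equal $Y$. Thus more than $0.8d$ neighbors of $v$ belong to $P$ and have value $Y$. By Lemma~\ref{lem:exp}(b), the value $Y$ has density greater than $0.79$. The case $\min_{v\in P}y_v<y_0$ is symmetric, and in the remaining case $y=y_0$ throughout $P$.

In every case, one value in $[y_-,y_+]$ has density greater than $0.79$. By Lemma~\ref{lem:exp}(a), all but a $\xi+(\nu/0.29)^2\le\gamma$ fraction of the outputs equal it.
\end{proof}

\subsection{Correctness}
\begin{proof}[Proof of Theorem~\ref{thm:tables}]
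Give each entry of a table indexed by $I$ a voting circuit of width $M/|I|$. Its outputs are the \emph{replicas} of the entry, and the value of the entry is a most frequent replica value. For a vote at levels $(p,q)$, the inputs are all replicas in the corresponding fiber, and we use the levels $(p+g,q-g)$ with $g=(q-p)/3$. For a local rule, we use the default levels, and each input comes from its own gadget for $F_i$. Since $\pi_j$ is balanced, the $j$th arguments of these $M$ gadgets can be matched bijectively with the $M$ replicas of $g_j$, respecting $\pi_j$.

Take $\delta_*=\gamma\xi$ for small $\gamma$. In a table with at most $\delta_*M$ violated gates, all but a $\gamma$ fraction of the voting circuits meet the hypothesis of Lemma~\ref{lem:vote}. So at most $2\gamma M$ replicas differ from their entries. If this also holds for the tables being read, only $O(\gamma)M$ voting inputs differ from their intended values. By Markov's inequality, all but a $\zeta/2$ fraction of the entries have only an $O(\gamma/\zeta)$ fraction of wrong inputs. We make this less than $g$ for every vote and less than $1/3$, and take $\gamma\le\zeta/2$. This proves the first claim.

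For a scalar, repeatedly replace the current replicas by their neighborhood medians in a $(1/100)$-expander and keep half of them, until one remains. Clip this last value. This takes $O(M)$ gates. If no gate is violated, Lemma~\ref{lem:exp}(a) keeps the fraction of wrong values below $1/10$ at every step, so the last value is correct.
\end{proof}

\section{Processors}\label{sec:proc}
\subsection{Model}
A \emph{processor network} is a directed multigraph, possibly with loops, with in-degrees and out-degrees at most $\Delta$. A vector $w_e$ is received on each edge $e$. The tail of $e$ sends $\varphi_e(w)$, where $\varphi_e$ is a radical map of the vectors $w$ that the tail receives. Some edges, on which a single number is sent, are \emph{sign edges}.

\begin{theorem}[Implementing processors]\label{thm:proc}
For every $\Delta$ there are constants $C,K$ with the following property. Fix any bound on the size of the programs $\varphi_e$. A network of $n$ processors can be converted in polynomial time into a circuit of fan-out at most $C$ with $O(n)$ gates, each owned by a processor. Every $\delta$-solution determines at most $C\delta n$ \emph{faulty} processors, each owning a violated gate. It also determines a vector $w_e$ with $\|w_e\|\le K$ on each edge entering a nonfaulty processor, such that:
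\begin{itemize}
\item If both ends of $e$ are nonfaulty and $\|\varphi_e(w)\|_1\le1$, then $w_e=\varphi_e(w)$ on an ordinary edge. On a sign edge, $w_e=\sgn\varphi_e(w)$ under the additional condition $\varphi_e(w)\ne0$.
\item If $e$ carries a single number and its head owns no violated gate, a designated variable equals $\clip{5w_e}$.
\end{itemize}
\end{theorem}
The constants $C$ and $K$ do not depend on the size of the programs, although the constant in $O(n)$ does.

We implement a processor by a bounded number of tables. We first choose a large multiple $J$ of ten, depending only on $\Delta$. We then choose a small $\alpha>0$, depending on $J$, with $1/\sqrt\alpha$ an integer. The dimension $k$ of the cube is chosen last. No range, local function, or voting level will depend on it.

Write $f\approx_jg$ if $f=g$ outside a set of measure at most $j\alpha$. Until the end of the section, assume that each rule under discussion holds outside measure $\alpha/100$. In particular, rules for scalars hold exactly.

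For an integer $j\ge1$, let $\Tail_j(f)$ be the scalar obtained by tabulating $|f|$ and voting at levels $(1-1.8j\alpha,1-1.2j\alpha)$. Then
\begin{itemize}
\item $|f|\le\Tail_j(f)$ outside measure $2j\alpha$, and in particular $\Tail_j(f)\ge0$;
\item if $|f|\le\tau$ outside measure $j\alpha$, then $\Tail_j(f)\le\tau$.
\end{itemize}

\subsection{Sanitizing a Table}
Given $a\in\Omega$, choose a uniform point $b\in\Omega$ and a uniform set of coordinates. Exchange these coordinates of $a$ and $b$ to obtain $a'$ and $a''$. Then
\begin{equation}\label{eq:exchange}
 a=a'+a''-b ,
\end{equation}
and each of $a',a''$ is distributed as in the definition of $T_{1/2}$. For a table $f$ on $\Omega$, put $f^\circ(a)=(f(a)-f(-a))/2$. An \emph{estimate} of $f$ at $a$ is $f^\circ(a')+f^\circ(a'')-f^\circ(b)$.

Tabulate the mean of $36^2$ independent estimates, indexing by $a$ and all random choices. Every queried point is uniform, so this is a local rule. Voting over the random choices gives a table $Vf$ on $\Omega$, whose range is three times that of $f$.

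\begin{lemma}[Contraction]\label{lem:contract}
Suppose that $f\approx_{100J}\ell_x+e$, where $e$ is orthogonal to all linear forms. Then $Vf\approx_1\ell_x+e'$ for some $e'$ with $\|e'\|\le\|e\|/2$.
\end{lemma}
\begin{proof}
Let $E$ be the exceptional set, and let $p(a)$ be the probability that one of the $n_0=6\cdot36^2$ queries at $a$ lands in $E$. By~\eqref{eq:hyper}, $\|p\|\le n_0(100J\alpha)^{4/5}$. For small $\alpha$, this gives
\begin{equation}\label{eq:hit}
 \Pr_a[p(a)>1/20]\le400n_0^2(100J\alpha)^{8/5}\le\alpha/2 .
\end{equation}
Outside a further measure $\alpha/5+\alpha/100$, the local rule fails for at most $1/20$ of the random choices and the vote is correct.

An estimate of $\ell_x$ is exactly $\ell_x(a)$. An estimate of $e$ has mean $2T_{1/2}e^\circ(a)$. Since $e^\circ$ has Fourier levels at least three, $\|2T_{1/2}e^\circ\|\le\|e\|/4$. The standard deviation $v(a)$ of this estimate satisfies $\|v\|\le3\|e\|$. By Chebyshev's inequality, the mean of $36^2$ estimates deviates by more than $v(a)/12$ with probability at most $1/9$. As $1/20+1/20+1/9<1/3$, outside measure $\alpha$ we obtain
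\[
 |Vf-\ell_x-2T_{1/2}e^\circ|\le v/12 .\qedhere
\]
\end{proof}

A \emph{best fit} of $f$ is a representation $f\approx_{100J}\ell_x+e$ with $\|e\|$ minimal. It exists because there are finitely many exceptional sets, each giving a least-squares problem. Its error $e$ is orthogonal to linear forms, since otherwise we could move the linear part of $e$ into $\ell_x$.

\begin{lemma}[Sanitizer]\label{lem:san}
There are a constant $K$ and a bounded number of rules that produce, from any table $u:\Omega\to[-1,1]$, a table $\San(u)\approx_1\ell_w$ for some $w$ with $\|w\|\le K$. If $u\approx_J\ell_{x^*}$, then $w=x^*$.
\end{lemma}
\begin{proof}
Put $\Gamma=11/\sqrt\alpha$ and $B=4\Gamma+3$. Use the rules
\begin{align*}
 u'&=Vu, & s&=\Tail_{2J}(u-u'), & \lambda&=\clip{\lambda+r-\Gamma s},\\
 z&=Vy, & r&=\Tail_3(z-u'), & y&=\clip{(1-\lambda)z+\lambda u'}_B,
\end{align*}
and output $z$. We have $|u'|\le3$ and $s\le4$. The equation for $\lambda$ gives
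\begin{equation}\label{eq:lambda}
 \lambda>0\ \Longrightarrow\ r\ge\Gamma s,\qquad \lambda<1\ \Longrightarrow\ r\le\Gamma s .
\end{equation}

\emph{The input.} Take a best fit $u\approx_{100J}\ell_x+e_u$. Lemma~\ref{lem:contract} gives $u'\approx_1\ell_x+e_0$ with $\|e_0\|\le\|e_u\|/2$. Since $|u-u'|\le s$ outside measure $4J\alpha$, minimality gives $\|e_u\|\le\|e_u\|/2+s$. Hence $\|e_0\|\le s$.

\emph{The feedback table.} If $\lambda=1$, clipping has no effect. If $\lambda<1$, then $r\le4\Gamma$, so $|z|\le B$ outside measure $6\alpha$. In both cases $y\approx_7(1-\lambda)z+\lambda u'$. Take a best fit $y\approx_{100J}\ell_w+e$. Then $z\approx_1\ell_w+e'$ with $\|e'\|\le\|e\|/2$, and
\[
 y\approx_9\ell_{(1-\lambda)w+\lambda x}+(1-\lambda)e'+\lambda e_0 .
\]
Minimality gives $\|e\|\le\|e\|/2+\lambda s$, so
\begin{equation}\label{eq:err}
 \|e\|\le2\lambda s .
\end{equation}
Compare the two representations of $y$. Outside measure $(100J+9)\alpha$, the form $\lambda\ell_{w-x}$ equals $(1-\lambda)e'+\lambda e_0-e$, which has norm at most $4\lambda s$. By~\eqref{eq:anti}, $\lambda\|w-x\|\le8\lambda s$.

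\emph{Exactness.} Suppose that $\lambda>0$. Then $z-u'$ agrees outside measure $2\alpha$ with a function of norm at most $10s$. Markov's inequality gives $r\le10s/\sqrt\alpha$. Together with~\eqref{eq:lambda}, this forces $r=s=0$. Thus $\lambda s=0$ and $r\le\Gamma s$ in all cases. By~\eqref{eq:err}, $z\approx_1\ell_w$. Also $|z|\le B$ outside measure $6\alpha$, so~\eqref{eq:anti} gives $\|w\|\le K:=2B$.

Finally, suppose that $u\approx_J\ell_{x^*}$. Lemma~\ref{lem:contract} gives $u'\approx_1\ell_{x^*}$. Thus $s=0$, then $r=0$, and so $\ell_w\approx_8\ell_{x^*}$. By~\eqref{eq:anti}, $w=x^*$.
\end{proof}

\subsection{Products and Feedback}
A partial permutation matrix $P$ is the average of two signed permutation matrices. Therefore a local rule with two queries converts a table $\approx_j\ell_x$ into a table $\approx_{2j+1}\ell_{Px}$.

For products, fix $p$ with $p^2\le k$. Let $S_1$ shift coordinates down by one, discarding coordinate zero. Let $S_2$ shift coordinates cyclically up by $p$. Define
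\[
 Z(x,y)=\sum_{h=0}^{k-1}16^{-h}x_h\,S_2^hy .
\]
If $x$ and $y$ are supported on the first $p$ coordinates, then coordinate $hp+h$ of $Z(x,y)$ equals $16^{-h}x_hy_h$ for each $h<p$.

\begin{lemma}[Products]\label{lem:prod}
Fix a bound on $\|x\|$ and $\|y\|$. From tables $f\approx_5\ell_x$ and $g\approx_5\ell_y$, a bounded number of rules produce a table $\approx_{10}\ell_{Z(x,y)}$.
\end{lemma}
\begin{proof}
The bilinear form $Q^*(a,b)=\sum_h16^{-h}\ell_{S_1^hx}(a)\ell_{S_2^hy}(b)$ satisfies
\[
 Q^*(a,b)=\ell_x(a)\ell_y(b)+\tfrac1{16}Q^*(S_1^{\mathsf T}a,S_2^{\mathsf T}b).
\]
Its norm is at most $2\|x\|\|y\|$, so $|Q^*|$ is at most a fixed constant $B'$ outside measure $\alpha$.

Introduce a table $Q$ on $\Omega^2$. Applying~\eqref{eq:exchange} independently to both arguments gives a nine-query estimate that is exact on bilinear forms. Let $Q'$ be the vote over these estimates. Let $Q''$ be obtained from $Q'$ by the two-query rule that implements the substitution $(S_1^{\mathsf T}a,S_2^{\mathsf T}b)$ on bilinear forms. Close the cycle by
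\[
 Q(a,b)=\clip{f(a)g(b)+Q''(a,b)/16}_{B'} .
\]
Let $\tau$ be least such that $|Q-Q^*|\le\tau$ outside measure $100J\alpha$. The bound~\eqref{eq:hit} applies to the nine queries, because fully resampling one argument cannot increase the norm in~\eqref{eq:hyper}. As in Lemma~\ref{lem:contract}, it follows that $|Q'-Q^*|\le9\tau$ outside measure $\alpha$. The rule for $Q$ then gives $|Q-Q^*|\le9\tau/16$ outside measure $15\alpha$. Hence $\tau=0$ and $Q'\approx_1Q^*$.

Let $\bar a$ be $a$ with coordinate zero negated. We have $a_0(Q^*(a,b)-Q^*(\bar a,b))/2=\ell_{Z(x,y)}(b)$. Tabulate this expression using $Q'$ and vote over $a$.
\end{proof}

Call a map $\Phi:\R^k\to\R^k$ \emph{simple} if $\Phi(X)$ is a sum of at most $15(\Delta+3)$ terms $cPY$. Here $c\in\{1,-1,2,\frac12,\frac13\}$, $P$ is a partial permutation matrix, and $Y$ is one of the following: $X$; a vector $Z(P'X,P''X)$ for partial permutations $P',P''$; or a given vector for which a table $\approx_2\ell_Y$ is available. Put $K'=2+\Delta K$.

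\begin{lemma}[Feedback]\label{lem:loop}
Let $\Phi$ be simple. Suppose that $\|\Phi(X)\|\le K'$ whenever $X=\lambda\Phi(X)$ for some $\lambda\in[0,1]$. Then a bounded number of rules produce a table $F\approx_2\ell_X$ with $X=\Phi(X)$.
\end{lemma}
\begin{proof}
Put $R=2K'/\sqrt\alpha$. Let $U$ be the table obtained by evaluating $\Phi$ on $F$ with the preceding constructions. Set
\[
 s=\Tail_{J/5}(U),\qquad \lambda=\clip{2-2s/R},\qquad F=R\cdot\San(\clip{\lambda U/R}_1).
\]
Whatever $U$ is, Lemma~\ref{lem:san} gives $F\approx_2\ell_X$ for some $X$ with $\|X\|\le RK$. Lemma~\ref{lem:prod} therefore applies, and each term of $\Phi$ is computed correctly outside measure $21\alpha$. For $J$ large in terms of $\Delta$, we get $U\approx_{J/10}\ell_{\Phi(X)}$.

If $\lambda>0$, then $s<R$, so clipping affects measure at most $2J\alpha/5$. If $\lambda=0$, it has no effect. The sanitizer's input is thus $\approx_J\ell_{\lambda\Phi(X)/R}$, which gives $X=\lambda\Phi(X)$. By hypothesis and Markov's inequality, $|U|\le R/2$ outside measure $(J/10+1)\alpha$. So $s\le R/2$ and $\lambda=1$.
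\end{proof}

\subsection{Correctness}
\begin{lemma}[Evaluation]\label{lem:eval}
Let $\varphi$ be radical and let $k$ be sufficiently large. Suppose that its input $w$ consists of at most $\Delta$ vectors $w_e$ of norm at most $K$, given by tables $\approx_1\ell_{w_e}$. A bounded number of rules produce a table that is $\approx_5\ell_{\varphi(w)}$ whenever $\|\varphi(w)\|_1\le1$. The number of rules, and their ranges, functions, and levels, can be chosen from bounds and finite sets independent of $\varphi$.
\end{lemma}
\begin{proof}
We first compute $2^{-m}\varphi(w)$ for a large integer $m$. Represent each value $v$ in the program for $\varphi$ by a coordinate of $X$ intended to equal $2^{-m}v$. The inputs, and the constant $1$ supplied by the table $a\mapsto a_0$, enter through chains of $m$ halvings. Express $v=\sqrt[3]u$ and $v=1/(1+u^2)$ by the respective equations
\[
 v=v-v\cdot(v\cdot v)+u,\qquad v=1-(u\cdot u)\cdot v .
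\]
Number all products $0,\ldots,p-1$. Place copies of the operands of product $h$ in position $h$ of $P'X$ and $P''X$. Follow the corresponding coordinate of $Z(P'X,P''X)$ by a chain of $m+4h$ doublings.

After inserting copies, each coordinate is used at most three times, and each equation has at most three terms. A bipartite graph of degree at most three is a union of three matchings. Treating each coefficient and each source vector separately, we see that these equations have the form $X=\Phi(X)$ with $\Phi$ simple. Every solution has the intended values.

We verify the hypothesis of Lemma~\ref{lem:loop}. Suppose that $X=\lambda\Phi(X)$. The represented values then satisfy the program equations with every term multiplied by some $\lambda^j$, where $1\le j\le O_\varphi(m)$. A reciprocal satisfies $v=\lambda^i-\lambda^ju^2v$, so $|v|\le1$. A cube root satisfies
\[
 (1-\lambda)|v|+\lambda^j|v|^3\le|u| .
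\]
Either $1-\lambda\ge1/(2j)$ and $|v|\le2j|u|$, or $\lambda^j\ge1/2$ and $|v|^3\le2|u|$. By induction through the program, all represented values are bounded by a polynomial in $m$ that depends only on $\varphi$ and $K$. Each coordinate of $\Phi(X)$ outside the halving chains is therefore at most $2^{-m}\operatorname{poly}(m)$ in absolute value. These coordinates have total norm at most one for large $m$. The halving chains contribute norm at most $1+\Delta K$. Hence $\|\Phi(X)\|\le K'$.

Now apply Lemma~\ref{lem:loop} a second time, with $2^{-m}\varphi(w)$ as a given input, to chains of $m$ doublings. For every $\lambda$, this second system satisfies $\|\Phi(X)\|_1\le2\|\varphi(w)\|_1\le2$. A partial permutation extracts the output.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proc}]
For each edge, its tail uses Lemma~\ref{lem:eval} to produce a table $f$. Its head forms $u=\clip f_1$ on an ordinary edge, or $u=\clip{u+f}_1$ on a sign edge, and sanitizes $u$. The resulting vector, truncated to the length of the message, is $w_e$. For the designated variable, recover the scalar $5w_e$ by voting on $\frac52a_0(\San(u)(a)-\San(u)(\bar a))$.

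Choose one $k$ for all the programs, and apply Theorem~\ref{thm:tables} with $\zeta=\alpha/100$. Call a processor faulty if one of its tables owns more than $\delta_*M$ violated gates. Each processor owns $O_\Delta(M)$ gates, so $O_\Delta(\delta n)$ processors are faulty.

In a nonfaulty processor, the preceding lemmas apply, since only the rule for $u$ reads another processor's table and Lemma~\ref{lem:san} allows arbitrary $u$. Suppose that both ends of $e$ are nonfaulty and $\|\varphi_e(w)\|_1\le1$. On an ordinary edge, $u\approx_6\ell_{\varphi_e(w)}$. On a sign edge, the rule forces $u(a)=\sgn f(a)$ wherever $f(a)\ne0$, so $u\approx_6a_0\sgn\varphi_e(w)$ if $\varphi_e(w)\ne0$. Lemma~\ref{lem:san} gives the claimed $w_e$.
\end{proof}

\section{Sites}\label{sec:sites}
We next allow many links and many comparisons at one node.

\subsection{Model}
A \emph{switch} for a real number $h$ is a number $c\in[0,1]$ with $c=1$ if $h\le0$ and $c=0$ if $h\ge1$.

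\begin{definition}[Site network]
A site network is a directed multigraph in which every site has $D$ incoming and $D$ outgoing \emph{links}. A link carries finitely many real messages, each assigned to a round. A site receives a vector $w$ of messages and has radical functions $h_1(w),\ldots,h_q(w)$. A \emph{state} is a pair $(w,c)$ in which $c_r$ is a switch for $h_r(w)$ for every $r$. Each message sent is a radical function of $(w,c)$. We require that:
\begin{itemize}
\item first-round messages have absolute value at most $5$ in every state;
\item every later message depends on $w$ only through messages of earlier rounds.
\end{itemize}
One first-round message of each site is \emph{displayed}.
\end{definition}
First-round messages may depend on all of $w$, which is how cycles enter.

\begin{theorem}[Implementing sites]\label{thm:sites}
There is an absolute constant $C$ with the following property. Fix $q\ge1$, a multiple $D$ of $10q2^q$, and bounds on the number of rounds and the size of the site programs. A network of $n$ sites can be converted in polynomial time into a circuit of fan-out at most $C$ with $O(n)$ gates, each owned by a site. Every $\delta$-solution assigns states to some sites and declares all but a $C\delta$ fraction of the links \emph{good}, such that:
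\begin{itemize}
\item both ends of a good link have states, and its messages are received as sent;
\item a link is good if neither end owns a violated gate;
\item a site owning no violated gate has a state, and a designated variable equals its displayed message clipped to $[0,1]$.
\end{itemize}
\end{theorem}

\subsection{Gate Construction}
Replace a site by a \emph{cloud} of $D$ processors joined by a $d_0$-regular $(1/100)$-expander. Each processor handles one incoming and one outgoing link. It also has a sign loop and a loop on which it sends one fifth of the displayed message. Thus $\Delta=d_0+3$ is an absolute constant. We apply Theorem~\ref{thm:proc} to the following programs.

\paragraph{Routing.}
We use Upfal's scheme~\cite{Upf94}. To send a number from $i$ to $i'$ within a cloud, forward it along every simple path between them. For each core containing $i$ and $i'$, consider the set of paths inside that core. These sets intersect pairwise. Indeed, each component of the intersection of two cores has density greater than $0.79$ by Lemma~\ref{lem:exp}(b), so there is only one component. The receiver applies the function of Lemma~\ref{lem:maj} for this family. Transmission is then correct within any core whose processors and edges operate correctly.

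\paragraph{Computing the State.}
Label the processors by triples $(j,S,l)$, with $j\in[10q]$, $S\subseteq[q]$, and $l\in[D/(10q2^q)]$. Every processor performs four steps.
\begin{enumerate}
\item Use Lemma~\ref{lem:byz}, over the routing scheme, to distribute each incoming link message separately. Call the resulting vector $w$.
\item Send $\prod_{r\in S}(h_r(w)-2^{-j})$ through the sign loop. Distribute the answers $b_{j,S,l}$ in the same way.
\item For each $r$, apply a majority function to all products $b_{j,S,l}\,b_{j,S\triangle\{r\},l}$. Call the result $b_r$, and put $c_r=\sigma((1-b_r)/2)$.
\item Send the link messages and the displayed message prescribed by $(w,c)$.
\end{enumerate}

\paragraph{Scaling.}
We must respect the norm condition in Theorem~\ref{thm:proc}. Order the messages into stages as follows. First come the link messages of round one, then the successive cloud messages that distribute them, then the link messages of round two, and so on. The messages of step~2 come last. A message of stage $s$ is multiplied by a power of two $\epsilon_s$ when sent, and is divided by $\epsilon_s$ when received. Answers on sign loops are not divided.

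At a nonfaulty processor, a received value of stage $s$ is bounded by $K/\epsilon_s$. Outside the first stage, every value sent is a continuous function of values received in earlier stages and of the numbers $c_r\in[0,1]$. There are finitely many possible cloud programs. We can therefore choose $\epsilon_1,\epsilon_2,\ldots\le1$ successively, independently of $n$, so that every vector sent by a nonfaulty processor on a cloud edge or sign loop has $\ell_1$-norm at most one. The same holds on its outgoing link and display loop, provided that its first-round messages are bounded by $5$.

\subsection{Correctness}
\begin{proof}[Proof of Theorem~\ref{thm:sites}]
Let $T$ be the set of faulty processors in a cloud. If $|T|\le D/1000$, choose a core $P$ by Lemma~\ref{lem:exp}(c). Otherwise put $P=\varnothing$. In either case at most $1000|T|$ processors are omitted. Declare a link good if both of its processors lie in the chosen cores. All but an $O(\delta)$ fraction of the links are good, with an absolute implied constant.

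Consider a cloud with $P\ne\varnothing$. By the choice of scales, the edges within $P$ and the sign loops at $P$ operate correctly. Since $|P|\ge0.998D$, Lemma~\ref{lem:byz} applies. All processors in $P$ obtain the same $w$, which contains the messages they actually received. They also obtain the same signs, and hence the same $c$.

At most $q$ of the $10q$ thresholds $2^{-j}$ equal one of the numbers $h_r(w)$. Hence, for each $r$, at least an $0.89$ fraction of the products in step~3 equal $\sgn(h_r(w)-2^{-j})$. So $b_r=-1$ if $h_r(w)\le0$, and $b_r=1$ if $h_r(w)\ge1$. Thus $(w,c)$ is a state. Its first-round messages are bounded by $5$, so good links and the display loops at $P$ operate correctly too. Finally, if a cloud owns no violated gate, then $P$ is the whole cloud.
\end{proof}

\section{Gap Amplification}\label{sec:amp}
\begin{theorem}[Amplification]\label{thm:amp}
There are constants $\delta_1>0$ and $\Lambda$ with the following property. An $N$-gate circuit $\Gc$ of fan-out at most three can be transformed in polynomial time into a circuit $\Gc'$ of fan-out at most two, with between $N$ and $\Lambda N$ gates. Each variable $z$ of $\Gc$ has its own designated variable $z'$ in $\Gc'$. For every $\delta$-solution $y$ of $\Gc'$ with $\delta\le\delta_1$, there is a $(\delta/10)$-solution $x$ of $\Gc$ with $x_z=y_{z'}$ for all but $\Lambda\delta N$ variables $z$.
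\end{theorem}

\subsection{Soft Gates}
A \emph{soft gate} is a pair $(g,h)$ of polynomials in its inputs $u$. It is satisfied if its output equals $c\,g(u)$ for some switch $c$ for $h(u)$. We use
\[
 \fuse(g)=(g,\ g^2-9)\qquad\text{and}\qquad\step(r)=\bigl(1,\ (2-r)/4\bigr).
\]
Their outputs are bounded by $4$ for all real inputs, and $\fuse(g)$ outputs $g$ when $|g|\le3$.

\begin{lemma}\label{lem:soft}
Each gate in~\eqref{eq:gates} is enforced exactly, for inputs in $[0,1]$, by six soft gates.
\end{lemma}
\begin{proof}
Write the gate as $x=\clip p$, where $p$ is $1-u$, $u+v$, or $u^2$. For $j\in\{0,1\}$, use
\[
 a=\fuse(p),\qquad r_j=\fuse\Bigl(r_j+\frac{a-j}8\Bigr),\qquad b_j=\step(r_j),\qquad x=\fuse\bigl(ab_0-(a-1)b_1\bigr).
\]
Then $a=p$. Put $s=(a-j)/8$, so $|s|\le1$. The second equation says that $(1-c)(r_j+s)=s$ for its switch $c$. If $s>0$, then $c<1$ and $r_j+s>0$. Hence $r_j+s>3$, so $r_j>2$ and $b_j=1$. Symmetrically, $s<0$ gives $b_j=0$. Therefore $ab_0-(a-1)b_1=\clip a$, including when $a\in\{0,1\}$.
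\end{proof}

\subsection{Gate Construction}
Replace $\Gc$ by $n=6N$ soft gates. Form a $d$-regular $(1/2)$-expander $G$ on these gates that contains every wire and a loop at every vertex. This is possible for an absolute constant $d$: pad the wiring with loops and add a $(1/4)$-expander of sufficiently large degree. Label the edges leaving each vertex by $[d]$. Fix a large constant $t$ and put $q=2td^t$.

\paragraph{Sites and Links.}
There is one site at each vertex. For every starting vertex, length $L\in[2t]$, and label sequence in $[d]^{2t}$, create $10q2^q$ links to the endpoint of the walk given by the first $L$ labels. Every site has $D=2td^{2t}\cdot10q2^q$ links in each direction. To send a number \emph{along a walk}, send it on all links created for that walk, and let the receiver apply a majority function.

\paragraph{Committees.}
The committee of a soft gate $z$ has one member for each $s\in\{0,\ldots,t-1\}$ and each label sequence in $[d]^t$. This member lives at the endpoint of the walk from $z$ given by the first $s$ labels. Each site hosts $td^t$ members.

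For a directed edge $e$ from $z$ to $\bar z$, each member of $z$ has a \emph{channel} to each member of $\bar z$. It uses the reverse of the first member's walk, then $e$, then the second member's walk. To transmit within a committee, a member sends a number through every member as a relay, using the channels of the loop. The receiver applies a majority function. To \emph{agree} on a number, the committee runs Lemma~\ref{lem:byz} over these transmissions and applies a majority function to the output vector.

Each member of a soft gate $(g,h)$ runs the following program.
\begin{enumerate}
\item Send its \emph{opinion}, defined in step~4, on all its outgoing channels.
\item For each input of the gate, apply a majority function to the opinions received from that input's committee. Agree on the results, obtaining $u$.
\item Take a switch for $h(u)$ and transmit it to itself. Agree on the values so received, obtaining $\bar c$.
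\item Put $o=\sigma(\bar c)g(u)$. The opinion is $c'o$, where $c'$ is a switch for $o^2-16$.
\end{enumerate}
Because of the transmission to itself, both $h(u)$ and $o^2-16$ are radical functions of received messages alone. Opinions are bounded by $5$ in every state and form the first round. So this is a site network with $q$ switches per site. At the site $z$, display the opinion of a member of $z$ with $s=0$.

Apply Theorem~\ref{thm:sites} and reduce the fan-out to two, obtaining $\Gc'$. The designated variable of an original variable is the display variable of the soft gate that outputs it.

\subsection{Correctness}
\begin{proof}[Proof of Theorem~\ref{thm:amp}]
Fix a $\delta$-solution. In this proof, constants implied by $O(\cdot)$ do not depend on $t$. A walk is \emph{bad} if at most half of its links are good, and a channel is bad if its walk is. Choose a random walk with uniform starting point and uniform length in $[2t]$. This is the walk of a uniform link, so it is bad with probability $\omega=O(\delta)$.

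Put $\kappa=1/(200d)$. A directed edge of $G$ is \emph{bad} if more than a $\kappa$ fraction of its channels are bad. Let $\beta$ be the fraction of bad edges, and let $Y$ count the steps of the random walk that use them.

A given walk of length $L$ has probability $1/(2tnd^L)$. Each of its positions accounts for at most a $t^{-2}d^{1-L}$ fraction of the channels of the edge in that position. Summing over the $\beta nd$ bad edges gives
\[
 \E[Y\cdot\mathbf 1_{\text{bad walk}}]\ge\kappa t\beta/2 .
\]
By the spectral bound, two steps at distance $j\ge1$ both use bad edges with probability at most $\beta^2+2^{1-j}\beta$. Hence $\E Y^2\le10t\beta+4t^2\beta^2$, and Cauchy--Schwarz gives
\[
 \kappa^2t^2\beta^2/4\le\omega(10t\beta+4t^2\beta^2).
\]
Choose $\delta_1$ so that $\omega\le\kappa^2/32$. Then $\beta\le80\omega/(\kappa^2t)=O(\delta/t)$.

Call a soft gate \emph{healthy} if none of its incoming or outgoing edges is bad. All but $O(\delta n/t)$ gates are healthy. A member of a healthy gate is \emph{loyal} if, on each incoming and each outgoing edge, at most a tenth of its channels are bad. By Markov's inequality, at most a $20d\kappa=1/10$ fraction of the members are not loyal. The site of a loyal member has a state, because it has a good link.

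Between two loyal members, at least $80\%$ of the relays use no bad channel. Their transmissions are therefore correct, and Lemma~\ref{lem:byz} applies. All loyal members obtain the same $u$ and the same $\bar c$. If $h(u)\le0$ or $h(u)\ge1$, they start step~3 with the same switch. Thus $\sigma(\bar c)$ is a switch for $h(u)$ in every case. Consequently $|o|\le4$, and every loyal member has opinion $o$. Assign this value to the gate. Assign zero to unhealthy gates.

Suppose that a gate and its inputs are healthy. Each loyal member receives the assigned value of each input from at least $80\%$ of that input's committee. So $u$ consists of the assigned input values, and the soft gate is satisfied. Only $O(\delta n/t)$ soft gates are violated. Clip the values of the original variables to $[0,1]$ to obtain $x$. A block of six satisfied soft gates has output in $[0,1]$ whatever its inputs are, since the proof of Lemma~\ref{lem:soft} gives $x=\clip a$ for all $|a|\le4$. Hence an original gate holds whenever its block and those of its inputs are satisfied. So $x$ is an $O(\delta/t)$-solution of $\Gc$. Fix $t$ large enough that it is a $(\delta/10)$-solution.

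Finally, suppose that no site within distance $t$ of a soft gate $z$ owns a violated gate. Then $z$ is healthy, all its members are loyal, and its display variable equals its clipped value. Each violated gate spoils this condition for a number of gates bounded in terms of $t$. The size bound and the last claim follow for a large constant $\Lambda$.
\end{proof}

\section{Completeness Results}
\subsection{Generalized Circuits}
Iterating the amplification gives a statement from which both forms of the PCP theorem follow.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there is $\delta>0$ with the following property. Given a circuit $\Gc$ and a nonempty set $O$ of its variables, we can construct in polynomial time a circuit $\Gc'$ of fan-out at most three, a set $O'$ containing at least a third of its variables, and a balanced map $\pi:O'\to O$. For every $\delta$-solution $y$ of $\Gc'$, there is an exact solution $x$ of $\Gc$ with $y_i=x_{\pi(i)}$ for all but an $\eta$ fraction of $i\in O'$.
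\end{theorem}
\begin{proof}
To \emph{pad} an $N'$-gate circuit of fan-out two with $m\le N'$ marked variables, attach to each of them a chain of $\lceil N'/m\rceil$ copies. Each copy uses two complement gates. Mark only the copies. The result has at most $5N'$ gates and fan-out at most three, and at least a third of its variables are marked.

Let $\Gc_0$ be obtained by reducing the fan-out of $\Gc$ to two, marking $O$, and padding. Obtain $\Gc_{j+1}$ from $\Gc_j$ by applying Theorem~\ref{thm:amp}, marking $z'$ for each marked $z$, and padding. Write $N_j$ for the size of $\Gc_j$. Stop after $L=\lceil\log_2N_0\rceil$ rounds. Since $N_{j+1}\le5\Lambda N_j$, the construction takes polynomial time. Tracing copies back defines the balanced map $\pi$.

For $\delta'\le\delta_1/5$, a $\delta'$-solution of $\Gc_{j+1}$ restricts to a $5\delta'$-solution before padding, and so yields a $(\delta'/2)$-solution of $\Gc_j$. At most $5\Lambda\delta'N_j$ designated variables disagree with this solution, and at most $5\Lambda\delta'N_j$ chains contain a violated gate. So at most a $30\Lambda\delta'$ fraction of the marked variables differ from their parents.

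Start from a $\delta$-solution of $\Gc_L$ with $\delta<\min\{1,\delta_1/5,\eta/(60\Lambda)\}$. The resulting assignment of $\Gc_0$ violates at most $\delta2^{-L}N_0<1$ gates, so it is exact. The fractions of disagreeing marked variables sum to at most $60\Lambda\delta<\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Membership holds because an exact solution is a $\delta$-solution. For hardness, take a circuit with variables $x_1,\ldots,x_n$. Add gadgets for the Reed--Solomon encoding
\[
 c_j=\frac1n\sum_{i=1}^nx_i\Bigl(\frac j{4n}\Bigr)^{i-1},\qquad j\in[4n].
\]
Apply Theorem~\ref{thm:main} with $O=\{c_1,\ldots,c_{4n}\}$ and $\eta=1/10$. Given a $\delta$-solution, take a most frequent value in each fiber of $\pi$. The resulting word differs from the encoding of an exact solution in at most $0.8n$ positions. The Berlekamp--Welch algorithm corrects up to $\lfloor3n/2\rfloor$ errors using polynomially many field operations and equality tests~\cite{GS92}.
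\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Membership holds because a point within $\varepsilon$ of an exact solution in every coordinate is acceptable. For hardness, take a circuit with variables $x_1,\ldots,x_n$ and a target accuracy $2^{-m}$. We use shifted digit extraction, as in~\cite{DGP09}.

Put $S=10n$. For each $i\in[n]$ and $0\le j<S$, start from $v=2^{-m-1}(2^mx_i+j/S)$ and apply
\[
 b=\clip{2^{m+3}S(v-\tfrac12)},\qquad v\leftarrow\clip{2v-b}
\]
$m+1$ times, using fresh gadgets. This yields the binary digits of $\lfloor2^mx_i+j/S\rfloor$ unless $2^mx_i+j/S$ is within $1/(4S)$ of an integer. For each $i$, at most one $j$ is exceptional. So for at least $90\%$ of the shifts $j$, all digits are correct.

Fix a binary code with polynomial-time encoding and polynomial-time decoding from a constant fraction $\rho$ of errors~\cite{Spi96}. For each shift, feed the digits into a Boolean circuit for the encoder, using complement and clipped addition as NOT and OR. Let $O$ consist of all encoder outputs. Apply Theorem~\ref{thm:main} with $\eta=\rho/40$, and put $\varepsilon=\eta/6$.

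Let $\tilde y$ be within $\ell_1$-distance $\varepsilon N$ of a $\delta$-solution $y$, and let $x$ be the corresponding exact solution. At most a $6\varepsilon$ fraction of $O'$ has $|\tilde y_i-y_i|\ge1/2$. Round $\tilde y$ and take the majority in each fiber. Among the variables of $O$ with Boolean values, at most $2(\eta+6\varepsilon)|O|=\rho|O|/10$ are recovered incorrectly. Thus at most a tenth of the shifts have correct digits and yet more than a $\rho$ fraction of errors. At least $80\%$ of the shifts therefore decode to integer vectors that, after division by $2^m$, are within $2^{-m}$ of $(x_1,\ldots,x_n)$. Output the coordinatewise median, using zero for shifts that fail to decode.
\end{proof}

\subsection{Games and Auctions}
\begin{proof}[Proof of Theorem~\ref{thm:equilibria}]
Membership follows from membership for exact equilibria~\cite{EY10,Shi26}. For hardness, start from a circuit of bounded fan-out. It suffices to construct an instance with linearly many participants whose $\delta$-weak equilibria decode to $O(\delta)$-solutions. Each nonconstant variable will be a clipped affine function, with bounded slope, of its own participant's parameter. This also transfers constant average distance. Replacing gates by constant-size gadgets changes the fractions involved only by constant factors. Call a participant \emph{content} if it satisfies its equilibrium conditions.

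\paragraph{Graphical Games.}
After inserting copies, each gate has the form $x_i=\clip{p(x_j,x_k)}$, with distinct indices and $p\in\{1-u,\ u+v,\ uv\}$. Use the gadget of~\cite{DGP09}, with players $X_i,W_i$ and actions $0,1$. Player $X_i$ is paid for matching $W_i$. For action $0$, player $W_i$ is paid the action of $X_i$. For action $1$, it is paid $p$ evaluated at the actions of $X_j,X_k$. Let $x_i$ be the probability that $X_i$ plays $1$. If both players are content, then $x_i<p$ forces $x_i=1$, and $x_i>p$ forces $x_i=0$. Hence $x_i=\clip p$.

\paragraph{Auctions.}
Convert the circuit to the appropriate gate set by~\cite[Lemmas~4.1, 4.6, and~4.8, and Corollary~4.5]{Shi26}. These are constant-size replacements when the fan-out is bounded. Then use the auctions of~\cite[Sections~5--7]{Shi26}, with their one shared bidder split into private bidders. We record which conditions the proofs there use.
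\begin{itemize}
\item \emph{ROI pacing.} Give each constant gate its own copy of the bidder $\mathsf{One}$ and of that bidder's private item. In Lemma~5.3 of~\cite{Shi26}, the allocation and price of a readout item use only the conditions of the reading gate. Lemmas~5.4 and~5.5 use the conditions of a gate's bidders and the allocations of the adjacent readout items. The last case of Lemma~5.5 also uses the lower bound on the input multiplier, which is obtained from the same data at the input gate.
\item \emph{Throttling.} Give each item on which $\mathsf{Guard}$ bids its own guard, with budget one. A content guard participates with probability one, since it pays nothing. The payment formulas of Lemma~7.5 then hold for each bidder whose items have content guards. Lemmas~7.6 and~7.7 use only these formulas and the conditions of the gate's bidders. Decoding also uses the resulting ranges at the input gates.
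\item \emph{GSP.} Give each guard item its own owner, with budget one plus its value. The proof of Lemma~6.3 treats one bidder at a time, so its bounds hold for every content bidder. By the proof of Lemma~6.4, content bidders bid in $(V/16,4V]$ on an item set of base scale $V$, and these intervals are disjoint. Call an item set \emph{spoiled} if one of its owners is not content or an outside bid lies in its interval. A bidder owns at most four items, so a bidder that is not content spoils at most eight sets. Every other set occupies consecutive positions. Lemmas~6.5--6.7 use this property and the bidder conditions only for the item sets of a gate's bidders and of its input gates' bidders.
\end{itemize}
Decode constant gates as $1$. In each model, a decoded gate can fail only if a bidder that is not content, or a spoiled item set, lies within bounded distance of it in the circuit. Since the circuit has bounded degree, this affects an $O(\delta)$ fraction of the gates.
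\end{proof}

\section*{AI disclosure}
This paper was produced by an AI system. Its proofs have not been refereed or formally verified.

\end{document}
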